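\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,a4wide}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\II}{\mathcal I}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\m}{\mathbf m}
\newcommand{\s}{\mathbf s}
\newcommand{\cc}{\mathbf c}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\<{\langle}
\def\>{\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hyp}{Hypothesis}

\begin{document}
\title{Tunnel effect for semiclassical quantum Brownian motion}
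\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum particle in a potential with $n_0$ wells is coupled, with fixed friction, to an Ohmic heat bath whose temperature is of the order of Planck's constant (the Caldeira--Leggett model). We prove that the unitary evolution has exactly $n_0$ slow modes. For two wells, we show that the populations relax exponentially and we compute the rate with its prefactor. It is given by the formula of Wolynes above the crossover temperature, and by the bounce formula of Caldeira and Leggett below it. This is an Eyring--Kramers law for a quantum Hamiltonian system, obtained without any Markov or weak coupling approximation.
\end{abstract}
\maketitle

\section{Introduction}

Consider a quantum particle of unit mass, moving in a smooth potential $V:\R^d\to\R$ and coupled to a heat bath which exerts a friction $\gamma$. Planck's constant $h\in]0,1]$ is the small parameter, the temperature is $h/\tau$, and $\gamma,\tau>0$ are fixed. In this regime thermal activation and tunnelling compete. For the Ohmic bath of \cite{FKM,CL}, the position obeys the quantum Langevin equation
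\begin{equation}\label{qle}
\ddot q+\gamma\dot q+\nabla V(q)=\xi,\qquad
\<\xi_i(t)\xi_j(0)\>=\delta_{ij}\frac{\gamma h}{\pi}\int_\R\frac{\omega\,e^{-i\omega t}}{1-e^{-\tau\omega}}\,d\omega ,
\end{equation}
where $\xi$ is an operator valued Gaussian noise. Our aim is to find the law of the transitions between the wells of $V$.

The Hamiltonian system behind \eqref{qle} can be written as follows (see \cite{Ma}, and \cite{JP} for this type of representation). Let $\mathcal H$ be the bosonic Fock space over $L^2(\R,dr;\C^d)$, with vacuum $\Omega$, annihilation operators $a(r)$, number operator $\NN$ and fields $\varphi(u)=(a(u)+a^*(u))/\sqrt2$. We write $u(r)=(2\pi)^{-1/2}\int e^{-i\omega r}\hat u(\omega)d\omega$, so that $D=i\partial_r$ is the multiplication by $\omega$, and we call $L_0$ the second quantization of $D$. Set
\[
\Delta_M(\omega)=M-\omega^2+i\gamma\omega,\qquad
\hat g(\omega)=\frac1{|\Delta_1(\omega)|}\Big(\frac{2\gamma}{\pi}\,\frac{\omega}{1-e^{-\tau\omega}}\Big)^{1/2},
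\]
and let $q=\sqrt h\,\varphi(g)$ and $\tilde q=\sqrt h\,\varphi(\bar g)$, with one component for each basis vector of $\C^d$. If $V=|x|^2/2$, then $q_0(t)=e^{itL_0}qe^{-itL_0}$ is the stationary solution of \eqref{qle}, $\Omega$ represents the thermal state of the particle and the bath, and $\tilde q$ is the commuting copy of $q$ which comes with this representation. In general we put $W=V-|x|^2/2$, which will be bounded. The dynamics is generated by the self-adjoint Liouvillean
\[
L=L_0+h^{-1}\big(W(q)-W(\tilde q)\big),
\]
and $q(t)=e^{itL}qe^{-itL}$ solves \eqref{qle} for $t>0$. The thermal state is represented by Araki's vector $\Omega_V=e^{-\tau(L_0+W(q)/h)/2}\Omega$, which satisfies $L\Omega_V=0$ \cite{Ar}.

Waves come in from $r=+\infty$, meet the particle near $r=0$ and leave towards $r=-\infty$. To see relaxation one discards the waves that have left, as in the theory of Lax and Phillips \cite{LP}. Let $P_\pm$ be the projector on the states with no quantum in $\{\pm r>\ell\}$, and set
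\[
P=P_+P_-,\qquad Z(t)=Pe^{-itL}P,\qquad T=10\ell .
\]
In this introduction $\ell=h^{-2}$. The contraction $Z(T)$ will play the part of the transition operator of a random walk.

\medskip

For classical Markov dynamics the Eyring--Kramers law is well understood. The small eigenvalues were computed in \cite{BGK,HKN} for reversible diffusions and in \cite{HHS} for the Kramers--Fokker--Planck operator. Bony, H\'erau and Michel \cite{BHM} showed that the law extends to a nonlocal operator. Their semiclassical random walk has one eigenvalue exponentially close to $1$ for each well, these eigenvalues have Eyring--Kramers asymptotics, and metastability follows. We take these three statements as our model. Later work covers general Fokker--Planck operators \cite{BLM} and non-Gibbsian diffusions \cite{Ne}. All these results start from a Markov description of the bath.

For \eqref{qle} there is no such description, but the rate has been predicted since the 1980s. Wolynes \cite{Wo} found the quantum correction to the formula of Kramers. Caldeira and Leggett \cite{CL} found the tunnelling rate at zero temperature, and their formula was extended to positive temperature in \cite{GWH,LO}. The tunnelling formulas come from the ``$\Im F$'' rule of Langer \cite{La} and Affleck \cite{Af}, which reads the rate off the analytic continuation of a free energy and does not involve the dynamics. We refer to the review \cite{HTB}. Real-time derivations exist at a formal level, for a parabolic barrier \cite{AGI} or by steepest descent in a flux correlation function \cite{Ri,Law}. The rigorous studies of relaxation that we know of are perturbative in the anharmonicity \cite{Ma} or in the coupling \cite{JP,BFS}. To our knowledge, neither rate formula had been proved.

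\begin{hyp}\label{h1}
$V$ is a Morse function, and $\nabla W$ has compact support.
\end{hyp}

This is assumed throughout. We denote by $\m_1,\dots,\m_{n_0}$ the local minima of $V$. Our first result holds for all $\gamma,\tau>0$.

\begin{theorem}\label{t1}
There is $\alpha>0$ such that, for $h$ small enough, the spectrum of $Z(T)$ outside the disc $\{|z|\le h^\alpha\}$ consists of exactly $n_0$ eigenvalues, counted with multiplicity. They lie within $e^{-\alpha/h}$ of $1$. Moreover, $\|Z(mT)-Z(T)^m\|\le me^{-\alpha/h^2}$ for all $m\ge1$.
\end{theorem}

The rate is expressed in terms of the Euclidean action. Let $\T=\R/\tau\mathbb Z$, $\nu_n=2\pi n/\tau$ and, for a loop $x\in H^1(\T;\R^d)$,
\[
S(x)=\int_\T\Big(\frac12\,x\cdot Ax+V(x)\Big)d\sigma,\qquad A=-\partial_\sigma^2+\gamma|\partial_\sigma| .
\]
The Hessian of $S$ at $z$ is $Q_z=A+V''(z)$. We write $\det Q_z$ for the Fredholm determinant of $Q_z(A+1)^{-1}$, and $\det'Q_z=\lim_{\varepsilon\to0}\varepsilon^{-1}\det(Q_z+\varepsilon)$ when the kernel is a line. Points of $\R^d$ are identified with constant loops, and $\EE$ is the space of even loops. When $n_0=2$, let $S_*$ be the infimum of $\max S$ over the continuous paths from $\m_1$ to $\m_2$ in $\EE$. It is a critical value.

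\begin{hyp}\label{h2}
We have $n_0=2$. Up to the shift by $\tau/2$, the function $S|_\EE$ has only one critical point $x_*$ at the level $S_*$, and this point is non-degenerate.
\end{hyp}

We call $x_*$ and $x_*(\cdot+\tau/2)$ the \emph{passes}. By Lemma \ref{div} there are two cases, and we define $k_1,k_2$ in each of them.

\smallskip
\noindent\emph{Case A (activation).} The loop $x_*$ is a constant $\s$. Then $V''(\s)$ has exactly one negative eigenvalue $-\mu$, and the positive root $\lambda$ of $\lambda^2+\gamma\lambda=\mu$ satisfies $\lambda\tau<2\pi$. We set
\begin{equation}\label{kA}
k_j=\frac{\lambda}{2\pi}\bigg|\frac{\det V''(\m_j)}{\det V''(\s)}\bigg|^{1/2}
\prod_{n\ge1}\frac{\det(\nu_n^2+\gamma\nu_n+V''(\m_j))}{\det(\nu_n^2+\gamma\nu_n+V''(\s))}\;e^{-\tau(V(\s)-V(\m_j))/h}.
\end{equation}

\noindent\emph{Case B (tunnelling).} The loop $x_*$ is not constant. Then $\ker Q_{x_*}=\R\dot x_*$. We set
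\begin{equation}\label{kB}
k_j=\frac{\|\dot x_*\|_{L^2(\T)}}{\sqrt{2\pi h}}\,\bigg|\frac{\det Q_{\m_j}}{\det'Q_{x_*}}\bigg|^{1/2}e^{-(S_*-\tau V(\m_j))/h}.
\end{equation}

We can now state the main theorem.

\begin{theorem}\label{t2}
Under Hypotheses \ref{h1} and \ref{h2}, the two eigenvalues of Theorem \ref{t1} are real for $h$ small enough. One of them is $1+\OO(e^{-\alpha/h^2})$. The other one is $e^{-kT}$, where
\[
k=(k_1+k_2)(1+o(1))\qquad\text{as }h\to0 .
\]
\end{theorem}

\begin{remark}
Formula \eqref{kA} is that of Wolynes, and its prefactor tends to the one of Kramers as $\tau\to0$. Formula \eqref{kB} is the bounce formula of \cite{CL,GWH,LO}. For small $\tau$, Hypothesis \ref{h2} only asks that the double well $V$ have a single critical point at its own mountain pass level. For the quartic double well, made quadratic at infinity, Case A holds for every $\tau$ below the crossover value $2\pi/\lambda$, and Case B holds at least on an interval beyond it. These facts are checked in the appendix.
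\end{remark}

To describe a particle prepared in the well $\m_j$, let $V_j=V+C(1-\chi_j)$. Here $0\le\chi_j\le1$ is a cutoff with small support, equal to $1$ near $\m_j$, and $C$ is so large that $\m_j$ is the only global minimum of $V_j$. The \emph{local equilibrium} is the vector $e_j=\Omega_{V_j}/\|\Omega_{V_j}\|$.

\begin{corollary}\label{cor}
Under Hypotheses \ref{h1} and \ref{h2}, for every bounded continuous function $\chi$,
\[
\big\<e_1,\chi(q(t))e_1\big\>=p_1(t)\chi(\m_1)+(1-p_1(t))\chi(\m_2)+o(1),\qquad
p_1(t)=\frac{k_2+k_1e^{-(k_1+k_2)t}}{k_1+k_2},
\]
as $h\to0$, uniformly in $t\ge0$.
\end{corollary}

The populations are thus those of a two-state Markov chain which leaves $\m_j$ at rate $k_j$. We do not treat the crossover temperature itself, where $x_*$ is degenerate, nor the rates for more than two wells, and we do not estimate the $o(1)$.

The proof has two ingredients. The first is an ellipticity argument. The velocity of the particle is proportional to the difference between the incoming and the outgoing noise. A state which neither receives nor emits waves must therefore sit at a critical point of $V$, and this gives Theorem \ref{t1}. It reduces the problem to times polynomial in $1/h$. The second ingredient is an analogue of the truncated Gibbs states of \cite{HKN,BHM}, in which the cutoff is placed in the space of half-loops. Reflection positivity shows that the flux of such a quasimode has the right exponential size, and we integrate its correlation function. Flux correlation functions \cite{MST} and dividing surfaces in loop space \cite{VCM} are ideas from chemical physics.

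Section \ref{s2} collects the real-time identities. Section \ref{s3} introduces the Euclidean representation and the quasimodes. Theorem \ref{t1} is proved in Section \ref{s4}, and Theorem \ref{t2} and its corollary in Section \ref{s5}. The dividing surface is built in the appendix.

\section{Structure of the Liouvillean and first estimates}\label{s2}

The letters $C,\alpha$ denote positive constants independent of $h$, which may change from line to line. Scalar products are antilinear on the left, and vector indices are omitted. We write $u_t=u(\cdot-t)=e^{itD}u$ for functions and $B(t)=e^{itL}Be^{-itL}$ for operators. A \emph{field} is an operator $\varphi(u)+\text{const}$. Operator identities are understood on $\bigcap_m\mathcal D(\NN^m)$, which is preserved by the groups and the smooth cutoffs used below.

There are two antiunitary symmetries. The complex conjugation $J$ commutes with $e^{-itL}$ and $P_\pm$, fixes $\Omega_V$, and exchanges $q$ and $\tilde q$. We put $\tilde B=JBJ$. The time reversal, induced by $u(r)\mapsto\overline{u(-r)}$, commutes with $L,q,\tilde q$ and exchanges $P_+$ and $P_-$.

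For $0\le\sigma\le\tau/2$ let $g^\sigma=e^{-\sigma D}g$. Since $e^{-\tau\omega/2}\hat g(\omega)=\hat g(-\omega)$, we have $g^{\tau/2}=\bar g$. The functions $e^{-\sigma\omega}\hat g$ are analytic and $\OO(\<\omega\>^{-3/2})$ in a fixed strip. Hence, for some $\kappa>0$,
\begin{equation}\label{decay}
\sup_{0\le\sigma\le\tau/2}\|e^{2\kappa|r|}g^\sigma\|_{L^2}<\infty .
\end{equation}
The operators $q_0(t)$ and $\tilde q_0(t')$ commute, and $[q,q_0(t)]=ihG(t)$ for $t\ge0$, where $G$ is the retarded Green function of $\partial_t^2+\gamma\partial_t+1$. Duhamel's formula gives
\begin{gather}
a(r-t)(t)=a(r)-\frac{i}{\sqrt{2h}}\int_0^t\Big(g(r-t')\nabla W(q(t'))-\bar g(r-t')\nabla W(\tilde q(t'))\Big)dt',\label{pull}\\
q(t)=q_0(t)-\int_0^tG(t-t')\nabla W(q(t'))\,dt'\qquad(t\ge0).\label{volt}
\end{gather}

The incoming and outgoing noises are $\xi^\pm=\ddot q_0\pm\gamma\dot q_0+q_0$. Time reversal exchanges them. For real $f\in H^1(\R)$ we have $\xi^\pm(f)=\sqrt h\,\varphi(u)$, where
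\begin{equation}\label{noise}
\|e^{\kappa'r}u\|\le C\|e^{\kappa't}f\|_{H^1}\qquad\text{for }|\kappa'|\le\kappa .
\end{equation}
Also $[\xi^+(t),\xi^+(t')]=2i\gamma h\,\delta'(t-t')$, and $\xi^+(t)$ commutes with $q_0(t')$ for $t'<t$. The velocity $\dot q_0(0)$ is not an operator. We replace it by the field
\[
p=\int_0^\infty(\ddot\zeta-\gamma\dot\zeta+\zeta)(t)\,q_0(t)\,dt-\gamma q ,
\]
where $\zeta\in C_0^\infty([0,1[)$ equals $1$ near $0$. Formally $p=\dot q_0(0)+\int_0^\infty\zeta\xi^+$.

\begin{lemma}\label{lang}
\begin{enumerate}[i)]
\item We have $\ddot q\pm\gamma\dot q+\nabla V(q)=\xi^\pm$ on $\{\pm t>0\}$. If $f\in H^1_0(\R_\pm)$ and $\pm t\ge0$, then $\xi^\pm(f)(t)=\xi^\pm(f_t)$.
\item If $F\in C_0^\infty(]0,t[)$, then $\xi^-(F_{-t})(t)=\xi^+(F)+2\gamma\int\dot F(t')q(t')dt'$.
\item Let $M$ be a symmetric matrix, and let $G_M$ solve $\ddot G_M+\gamma\dot G_M+MG_M=0$ with $G_M(0)=0$, $\dot G_M(0)=1$. For $\cc\in\R^d$ and $t\ge0$,
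\begin{multline*}
q(t)-\cc=(\dot G_M+\gamma G_M)(t)(q-\cc)+G_M(t)p+\xi^+(f^{M,t})\\
-\int_0^tG_M(t-t')\big(\nabla V(q(t'))-M(q(t')-\cc)\big)dt',
\end{multline*}
where $f^{M,t}=G_M(t-\cdot)\mathbf 1_{[0,t]}-G_M(t)\zeta\in H^1_0(\R_+)$.
\item For $0\le t\le1$, $\|[\varphi(u),q(t)]\|\le C\sqrt h\|u\|$ and
\[
\|(\nabla V(q(t))-\nabla V(q))\Psi\|\le C\|(q(t)-q)\Psi\|+Ch\|\Psi\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For the sign $+$, i) follows from \eqref{volt} and from the fact that $\xi^+(f_t)$ commutes with $q$ and $\tilde q$ for all $t\ge0$. Time reversal gives the sign $-$. In ii), the left side equals $\int F(\ddot q-\gamma\dot q+\nabla V(q))$ by i), and we subtract the equation with the sign $+$.

Point iii) is a linear consequence of \eqref{volt}. When $q_0$ is smooth in $t$, it is the variation of constants formula. Every term passes to the limit when $q_0$ is mollified.

By Fourier inversion, $\|[B,\chi(Y)]\|\le C_\chi\|[B,Y]\|$ when $\chi\in C_0^\infty$ and $Y$ is a commuting family of self-adjoint operators. With \eqref{volt} and Gronwall's lemma this gives the first part of iv). For the second part, write $\nabla W$ as a Fourier integral, use
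\[
e^{iy\cdot q(t)}-e^{iy\cdot q}=i\int_0^1e^{isy\cdot q(t)}\,y\cdot(q(t)-q)\,e^{i(1-s)y\cdot q}ds,
\]
and move $q(t)-q$ to the right at the cost of $\OO(h|y|^2)$.
\end{proof}

We now allow any $\ell$ with $|\ln h|^2\le\ell\le h^{-2}$, and we set
\[
\delta=h^{-1/2}e^{-\kappa\ell}=\OO(h^\infty),\qquad
\|\Psi\|_\kappa^2=\|\Psi\|^2+\int e^{2\kappa|r|}\|a(r)\Psi\|^2dr .
\]
Since $1-P_\pm\le\int_{\pm r>\ell}a^*(r)a(r)dr$, we have $\|(1-P)\Psi\|\le e^{-\kappa\ell}\|\Psi\|_\kappa$.

\begin{lemma}\label{semi}
Uniformly in $t,t'\ge0$, $Z(t+t')=Z(t)Z(t')+\OO(\delta)$. The operators $\NN^{1/2}Z(2\ell)$ and $\NN^{1/2}Z(2\ell)^*$ are $\OO(\sqrt{\ell/h})$. For $t\in\R$, $\|e^{-itL}\Psi\|_\kappa\le Ch^{-1/2}e^{\kappa|t|}\|\Psi\|_\kappa$.
\end{lemma}

\begin{proof}
As $\nabla W$ is bounded, \eqref{pull} gives
\begin{equation}\label{pull2}
\|a(r)e^{-itL}\Psi\|\le\|a(r+t)\Psi\|+Ch^{-1/2}\Big|\int_r^{r+t}|g|\,\Big|\,\|\Psi\| .
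\end{equation}
The last claim follows. If $\Psi=P_+\Psi$, the first term on the right vanishes for $r+t>\ell$. Integrating the square over $r>\ell$, we get $(1-P_+)e^{-itL}P_+=\OO(\delta)$ for $t\ge0$. By time reversal and adjunction, $P_-e^{-itL}(1-P_-)=\OO(\delta)$. We may thus insert $P_-P_+$ between the two factors of $Pe^{-itL}e^{-it'L}P$, which is the first claim. For the second one, take $t=2\ell$, integrate over $|r|<\ell$, and use time reversal again.
\end{proof}

\section{Euclidean structure and quasimodes}\label{s3}

The Morse property is not used in this section, so that the lemmas also apply to the potentials $V_j$. Let $\mathbb P$ be the centered Gaussian measure on $C(\T;\R^d)$ with covariance $(A+1)^{-1}$. Let $\mathbb P_h$ be the law of $x=\sqrt h\,y$ under $\mathbb P(dy)$, and
\[
d\mathbb M_h=e^{-h^{-1}\int_\T W(x)}d\mathbb P_h .
\]
We write $\check x(\sigma)=x(-\sigma)$ and $x^\sigma=x(\cdot+\sigma)$, and $\|x\|$ is the uniform norm. By residues,
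\begin{equation}\label{kk}
\frac1{\nu^2+\gamma|\nu|+1}=\frac\gamma\pi\int_\R\frac{\omega^2\,d\omega}{|\Delta_1(\omega)|^2(\omega^2+\nu^2)} .
\end{equation}
Comparing Fourier coefficients, we see that the covariance of $y(0)$ and $y(\sigma)$ is $\frac12\int e^{-\sigma\omega}\hat g^2d\omega$ for $0\le\sigma\le\tau$. The covariance of $y(-\sigma)$ and $y(\sigma')$ is then $\frac12\<g^\sigma,g^{\sigma'}\>$ for $\sigma,\sigma'\in[0,\tau/2]$. By the Cauchy--Schwarz inequality, $y(\sigma)\mapsto g^\sigma/\sqrt2$ extends to a contraction. Its second quantization $\II$ maps the square integrable functionals of $x|_{[0,\tau/2]}$ into $\mathcal H$. This is the Osterwalder--Schrader map at positive temperature \cite{KL}. One checks on Wick monomials that $q$ and $\tilde q$ act as the multiplications by $x(0)$ and $x(\tau/2)$, that
\begin{equation}\label{aI}
a(r)\II F=\sqrt{h/2}\;\II\Big(\int_0^{\tau/2}g^\sigma(r)\frac{\delta F}{\delta x(\sigma)}d\sigma\Big),
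\end{equation}
and that $\<\II F,\II F'\>=\int\overline{F(\check x)}F'(x)d\mathbb P_h$. With $\II_VF=\II\big(Fe^{-h^{-1}\int_0^{\tau/2}W(x)}\big)$, this becomes
\begin{equation}\label{OS}
\<\II_VF,\II_VF'\>=\int\overline{F(\check x)}\,F'(x)\,d\mathbb M_h .
\end{equation}
We call $F$ \emph{cylindrical} if it is a smooth function, with polynomially bounded derivatives, of finitely many integrals $\int f_i\cdot x$, where the $f_i\in C_0^\infty(]0,\tau/2[;\R^d)$ do not depend on $h$. We then put $\dot F(x)=\partial_\sigma F(x^\sigma)|_{\sigma=0}$.

\begin{lemma}\label{FK}
If $F$ is cylindrical, then $L\II_VF=-\II_V\dot F$, and $e^{-\sigma L}\II_VF=\II_V(F(x^\sigma))$ for small real $\sigma$. Moreover $\Omega_V=\II_V1$, and $\Omega_{V_1}=e^{\tau L'/2}\Omega_V$ with $L'=L-h^{-1}(V_1-V)(\tilde q)$.
\end{lemma}

\begin{proof}
On functionals of $x|_{[\varepsilon,\tau/2-\varepsilon]}$, the operator $e^{-\sigma L_0}$ acts as the shift for $|\sigma|<\varepsilon$. Apply this to $F\exp(-h^{-1}\int_\varepsilon^{\tau/2-\varepsilon}W(x))$, differentiate at $\sigma=0$ and let $\varepsilon\to0$. Since $L_0$ is closed,
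\[
-L_0\II_VF=\II_V\dot F+h^{-1}(W(q)-W(\tilde q))\II_VF .
\]
This is the first formula. It shows that $\II_V(F(x^\sigma))$ solves $\partial_\sigma\Psi=-L\Psi$, and the second formula follows from the spectral theorem. The same computation shows that $\II(\exp(-h^{-1}\int_0^\sigma W(x)))$ solves $\partial_\sigma\Psi=-(L_0+W(q)/h)\Psi$, and that $\II_V(\exp(-h^{-1}\int_{\tau/2-\sigma}^{\tau/2}(V_1-V)(x)))$ solves $\partial_\sigma\Psi=L'\Psi$. It remains to take $\sigma=\tau/2$.
\end{proof}

We shall use the large deviation upper bound for Gaussian measures \cite{DS}. If $\CC$ is closed and $\mathcal W$ is continuous and bounded on $\CC$, then
\begin{equation}\label{ldp}
\limsup_{h\to0}h\ln\int_\CC e^{-\mathcal W/h}d\mathbb P_h\le-\inf_{x\in\CC\cap H^1}\Big(\frac12\<x,(A+1)x\>+\mathcal W(x)\Big).
\end{equation}
For a critical loop $z$, that is a solution of $(A+1)z=-\nabla W(z)$, let $d\mathbb M^z=e^{-\frac12\int_\T W''(z)y\cdot y}d\mathbb P$. This measure may be infinite.

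\begin{lemma}\label{lap}
Let $\CC_h$ be closed sets of loops which decrease to $\CC$ as $h\downarrow0$. Assume that $S|_\CC$ attains its minimum only at a critical loop $z$. Assume also that, in a fixed neighborhood of $z$, $\CC_h$ lies within $\OO(\sqrt h)$ of $z+\LL$, where $\LL$ is a closed subspace on which $Q_z$ is positive definite. Put $x=z+\sqrt h\,y$. Then, for all $m$,
\[
e^{S(z)/h}\int_{\CC_h}(1+\|y\|)^md\mathbb M_h\le C_m .
\]
If $F_h$ vanishes outside $\CC_h$, is $\OO((1+\|y\|)^m)$ and converges to $F_0(y)$ for each $y$, then $e^{S(z)/h}\int F_hd\mathbb M_h\to\int F_0\,d\mathbb M^z$.
\end{lemma}

\begin{proof}
The sublevel sets of $S$ are compact in $C(\T)$. So, by \eqref{ldp}, the region $\|x-z\|\ge\eta$ contributes $\OO(e^{-\alpha/h})$ for each $\eta>0$. The polynomial weight is harmless there, because $\|x\|$ has Gaussian tails. By the Cameron--Martin formula, the density of $e^{S(z)/h}\mathbb M_h$ with respect to $\mathbb P(dy)$ is
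\[
\exp\Big(-h^{-1}\int_\T\big(W(z+\sqrt hy)-W(z)-\sqrt h\,\nabla W(z)\cdot y\big)\Big).
\]
It tends to the density of $\mathbb M^z$ uniformly on bounded sets. For $\|x-z\|\le\eta$, it is at most $e^{C\eta\|y\|^2}$ times that density. Since $Q_z$ is a relatively compact perturbation of $A+1$, we have $\<y,Q_zy\>\ge\alpha\|y\|^2$ on $\LL$. Take $\eta$ small and apply \eqref{ldp} to $y/R$, with $R^{-2}$ in place of $h$. It shows that the set where $R\le\|y\|\le2R$, $\operatorname{dist}(y,\LL)\le C$ and $\|x-z\|\le\eta$ contributes $\OO(e^{-\alpha R^2})$, uniformly in $h$. Both claims follow.
\end{proof}

For an even critical loop $z=\sum_nz_ne^{i\nu_n\sigma}$, we set
\[
u_z=-\frac1{\sqrt2}\int_0^{\tau/2}g^\sigma\,\nabla W(z(\sigma))\,d\sigma,\qquad a_z(r)=a(r)-h^{-1/2}u_z(r).
\]
A family of vectors $\Psi$ is a \emph{wave packet at $z$} if, for every $m\ge0$,
\[
\int e^{2\kappa(|r_1|+\dots+|r_m|)}\|a_z(r_1)\cdots a_z(r_m)\Psi\|^2dr\le C_m .
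\]
Then $\|\Psi\|_\kappa=\OO(h^{-1/2})$. Call $\sqrt2\Re\<u,u_z\>$ the \emph{value at $z$} of the field $\sqrt h\,\varphi(u)$. A product of $m$ such fields with $\|u\|\le1$, each diminished by its value, is $\OO(h^{m/2})$ on $\Psi$. We shall combine this with the following consequence of the spectral theorem. If $B$ is self-adjoint, and $(B-b)^m\Psi$ and $(B-b')^m\Psi'$ are $\OO(h^{m/2})$ for all $m\ge0$, then
\begin{equation}\label{sep}
|\<\Psi',\Psi\>|\le C_m\big(1+|b-b'|/\sqrt h\big)^{-m}.
\end{equation}

\begin{lemma}\label{wp}
Let $\CC_h$ and $z$ be as in Lemma \ref{lap}, with $z$ even. Let $F$ be cylindrical, with all its derivatives in $y$ polynomially bounded uniformly in $h$. Assume that $x\in\CC_h$ whenever $x$ and $\check x$ belong to the support of $F$. Then $e^{S(z)/2h}\II_VF$ is a wave packet at $z$.
\end{lemma}

\begin{proof}
By \eqref{aI}, $a_z(r)$ acts on $\II_VF$ by applying to $F$ the operator
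\[
\frac1{\sqrt2}\int_0^{\tau/2}g^\sigma(r)\Big(\frac{\delta}{\delta y(\sigma)}-\frac{\nabla W(x(\sigma))-\nabla W(z(\sigma))}{\sqrt h}\Big)d\sigma .
\]
The quotient is $\OO(\|y\|)$, and its derivatives in $y(\sigma)$ are bounded. After $m$ steps we obtain the integral of $\prod_jg^{\sigma_j}(r_j)$ against a measure in $(\sigma_1,\dots,\sigma_m)$. The total variation of this measure is polynomially bounded in $\|y\|$ and vanishes outside the support of $F$. We conclude by \eqref{OS}, \eqref{decay} and Lemma \ref{lap}.
\end{proof}

\begin{lemma}\label{val}
The value at $z$ of $q$ is $z(0)$, and the value of $\xi^+(t)$ for $t>0$ is
\[
N_z(t)=-2\gamma\sum_{n\ge1}\nu_nz_ne^{-\nu_nt}.
\]
Wave packets at different loops have a scalar product $\OO(h^\infty)$. If $z$ is constant, $\tilde q$ has the value $z$, while $p$, $\tilde p$, and $\xi^\pm(t)$, $\tilde\xi^\pm(t)$ for $\pm t>0$, have the value $0$.
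\end{lemma}

\begin{proof}
Since $z$ is smooth and even, and $-\nabla W(z)=(A+1)z$, the value of $q_0(t)$ is
\[
X(t)=\sum_{n\in\mathbb Z}(\nu_n^2+\gamma|\nu_n|+1)z_n\,\frac\gamma\pi\int_\R\frac{\omega^2e^{-i\omega t}\,d\omega}{|\Delta_1(\omega)|^2(\omega^2+\nu_n^2)} .
\]
Thus $\dot X(0)=0$, and $X(0)=z(0)$ by \eqref{kk}. The operator $\partial_t^2+\gamma\partial_t+1$ multiplies the integrand by $\overline{\Delta_1}$. The only pole left in the lower half-plane is $-i|\nu_n|$, for $n\ne0$, and the residues give $N_z$. As $z(0)$ and $N_z$ determine $z$, the second claim follows from \eqref{sep}. If $z$ is constant, then $N_z=0$, the value of $p$ is $\dot X(0)+\int\zeta N_z=0$, and $u_z$ is invariant under the two symmetries.
\end{proof}

The action of $V_j$ has its only minimum at $\m_j$. By Lemmas \ref{lap} and \ref{wp}, $e_j$ is a wave packet at $\m_j$. By \eqref{ldp}, the probability in the state $e_j$ that $q$ or $\tilde q$ lies outside a fixed neighborhood of $\m_j$ is $\OO(e^{-\alpha/h})$. Since $e_j$ is annihilated by the Liouvillean of $V_j$, we obtain
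\begin{equation}\label{quasi}
Le_j=\OO(e^{-\alpha/h}),\qquad L'e_1=\OO(e^{-\alpha/h}),\qquad\<e_i,e_j\>=\delta_{ij}+\OO(e^{-\alpha/h}).
\end{equation}

\section{Localization at the critical points and first spectral results}\label{s4}

We say that a family $\Psi$ is \emph{incoming} if $\|B_1\cdots B_m\Psi\|\le C_m$ for all $m\ge0$, whenever each $B_j$ is a component of $h^{-1/2}\xi^+(f)$ or $h^{-1/2}\tilde\xi^+(f)$, with $f$ in the unit ball of $H^1_0(\R_+)$. By Lemma \ref{lang} i), this property is preserved by $e^{-itL}$, uniformly in $t\ge0$. The time reversed notion is called \emph{outgoing}. Let $\cc,\cc'$ be critical points of $V$ and $K\ge1$. An incoming family is \emph{localized at $(\cc,\cc')$ at scale $K$} if the $B_j$ may also be taken among the components of $(q-\cc,\,p,\,\tilde q-\cc',\,\tilde p)/(K\sqrt h)$.

Let $L^\flat$ be obtained from $L$ by replacing $W(q)$ and $W(\tilde q)$ with their Taylor polynomials of order two at $\cc$ and $\cc'$. This quadratic operator generates an evolution $B^\flat(t)$ which maps fields to fields. Formulas \eqref{pull} and \eqref{volt}, and Lemma \ref{lang} i)--iii), hold for it.

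\begin{lemma}\label{quad}
Let $\Psi$ be localized at $(\cc,\cc')$ at scale $K$, and let $t\ge0$.
\begin{enumerate}[i)]
\item There is a constant $\Lambda$, equal to $0$ if $\cc$ and $\cc'$ are minima and positive otherwise, such that $|q^\flat(t)-\cc|^m\Psi$ and $|\tilde q^\flat(t)-\cc'|^m\Psi$ are $\OO((K\sqrt h\,e^{\Lambda t})^m)$, and
\[
\|(e^{-itL}-e^{-itL^\flat})\Psi\|\le CtK^3\sqrt h\,e^{3\Lambda t}.
\]
\item If $\cc$ or $\cc'$ is not a minimum and $\Psi'$ is outgoing, then $|\<\Psi',e^{-itL^\flat}\Psi\>|\le Ce^{-\alpha t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The moment bounds come from Lemma \ref{lang} iii) with $M=V''(\cc)$, in which the integral vanishes. Since $|L-L^\flat|\le Ch^{-1}(|q-\cc|^3+|\tilde q-\cc'|^3)$, Duhamel's formula completes the proof of i).

For ii) we may assume, thanks to $J$, that $V''(\cc)$ has a unit eigenvector $e$ with eigenvalue $-\mu<0$. Let $\lambda>0$ solve $\lambda^2+\gamma\lambda=\mu$. Fix a nonzero $F\ge0$ in $C_0^\infty(]-1,0[)$, and put $B_-=h^{-1/2}e\cdot\xi^-(F)$ and $B_+=h^{-1/2}e\cdot\xi^+(F_1)$. The scalar $v(t)=h^{-1/2}[e\cdot q^\flat(t),B_+]$ vanishes near $t=0$ and solves $\ddot v+\gamma\dot v-\mu v=2i\gamma\dot F_1$. Hence $v(t)=v_0e^{\lambda t}+\OO(1)$ with $v_0\ne0$. By Lemma \ref{lang} ii), the number $\varkappa=|[B_-^\flat(t),B_+]|$ is at least $e^{\lambda t}/C$ for large $t$.

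By the Stone--von Neumann theorem, $(B_-^\flat(t)+i)^{-1}(B_++i)^{-1}$ is a direct sum of copies of an operator on $L^2(\R)$ whose Hilbert--Schmidt norm is $C\varkappa^{-1/2}$. Therefore
\[
|\<e^{itL^\flat}\Psi',\Psi\>|\le C\varkappa^{-1/2}\|(B_--i)\Psi'\|\,\|(B_++i)\Psi\|\le Ce^{-\lambda t/2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{rank}
For $|\ln h|^2\le\ell\le h^{-2}$, the operator $Z(T)$ is within $\OO(h^\alpha)$ of an operator of rank at most $n_0$.
\end{proposition}

\begin{proof}
Let $P'=P\,\mathbf 1_{\NN\le h^{-4}}$. By Lemma \ref{semi},
\[
Z(T)=Z(2\ell)P'e^{-6i\ell L}P'Z(2\ell)+\OO(\sqrt h).
\]
Let $\Upsilon,\Upsilon'$ be unit vectors in the range of $P'$. All the estimates below are uniform in these vectors. Put $\Psi=e^{-2i\ell L}\Upsilon$, and $\Psi'_t=e^{i(4\ell-t)L}\Upsilon'$ for $0\le t\le2\ell$. We have to study $\<\Psi'_0,\Psi\>$, and we note that $\<\Psi_0',\cdot\,\>=\<\Psi'_t,e^{-itL}\cdot\,\>$.

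For $f$ in the unit ball of $H_0^1(\R_+)$, we have $\xi^+(f)(2\ell)=\xi^+(f_{2\ell})=\sqrt h\,\varphi(u)$, and $u$ has norm $\OO(e^{-\kappa\ell})$ on $[-\ell,\ell]$ by \eqref{noise}. As $\Upsilon$ has at most $h^{-4}$ quanta, all of them in this interval, $\Psi$ is incoming. In the same way $\Psi'_t$ is outgoing. From \eqref{pull2} we also get
\begin{equation}\label{tails}
\int(1+e^{2\kappa r})\|a(r)\Psi\|^2dr+\int(1+e^{-2\kappa r})\|a(r)\Psi'_t\|^2dr\le h^{-C}.
\end{equation}
We set $K=h^{-1/50}$ and $n=|\ln h|^2$, and we fix $\chi\in C_0^\infty(\R^d;[0,1])$ equal to $1$ near $0$.

\medskip
{\bf Step 1.} We first localize at the critical points. Choose $\varrho^1,\varrho^2\in C_0^\infty(]0,1[)$ with $\int\varrho^1=\int t\varrho^2=1$ and $\int t\varrho^1=\int\varrho^2=0$. For a small fixed $\eta>0$, put $F^j(t)=\varrho^j(t/\eta)$ and
\[
Y_j=\xi^-(F^j_{-1})(1)=\xi^+(F^j)+2\gamma\int\dot F^j(t)q(t)dt,\qquad
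R=\chi\Big(\frac{Y_1}{\sqrt{Kh}}\Big)\chi\Big(\frac{Y_2}{\sqrt{Kh}}\Big).
\]
Since $\Psi'_1$ is outgoing, $Y_j\Psi'_0=\OO(\sqrt h)$, and so $R^*\Psi'_0=\Psi'_0+\OO(K^{-1/2})$. By Lemma \ref{lang} iv), the commutators of $Y_j$ with $q$, $p$ and $\xi^+(f)$ are $\OO(h)$. The scalar $[Y_1,Y_2]$ is also $\OO(h)$. Thus $\Xi=R\Psi$ satisfies
\begin{equation}\label{obs}
\|\xi^+(f)\Xi\|\le C\sqrt h\,\|f\|_{H^1_0(\R_+)},\qquad\Big\|\int\dot F^j(t)q(t)\Xi\,dt\Big\|\le C_\eta\sqrt{Kh}.
\end{equation}
Let $\mathfrak n=\|p\Xi\|+\|\nabla V(q)\Xi\|$. We use Lemma \ref{lang} iii) with $M=0$, for which $G_0(t)=(1-e^{-\gamma t})/\gamma$. With Lemma \ref{lang} iv) and Gronwall's lemma, it gives $\|(q(t)-q)\Xi\|\le C(t\mathfrak n+\sqrt h)$ on $[0,1]$, and then
\[
q(t)\Xi=q\Xi+G_0(t)p\Xi-\Big(\int_0^tG_0\Big)\nabla V(q)\Xi+\OO(t^3\mathfrak n+\sqrt h).
\]
Inserting this in \eqref{obs}, we find
\[
\eta\|p\Xi\|+\eta^2\|(\gamma p+\nabla V(q))\Xi\|\le C\eta^3\mathfrak n+C_\eta\sqrt{Kh}.
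\]
For $\eta$ small enough, this implies $\mathfrak n=\OO(\sqrt{Kh})$.

For each critical point $\cc$, let $\chi_\cc=\chi\big(\frac{q-\cc}{K\sqrt h}\big)\chi\big(\frac p{K\sqrt h}\big)$. Since $V$ is a Morse function and $|\nabla V|\to\infty$ at infinity, the bound on $\mathfrak n$ gives $(1-\sum\chi_\cc)R\Psi=\OO(K^{-1/2})$. Moreover $[\chi_\cc,R]=\OO(K^{-3/2})$. It follows that $\<\Psi'_0,(1-\sum\chi_\cc)\Psi\>=\OO(K^{-1/2})$. Commutators of fields are scalars, so $\chi_\cc\Psi$ is still incoming. We repeat the argument with $\tilde q$ and obtain
\begin{equation}\label{split}
\<\Psi'_0,\Psi\>=\sum_{\cc,\cc'}\<\Psi'_0,\Psi_{\cc\cc'}\>+\OO(K^{-1/2}),\qquad\Psi_{\cc\cc'}=\tilde\chi_{\cc'}\chi_\cc\Psi .
\end{equation}
For the same reason, $\Psi_{\cc\cc'}$ is localized at $(\cc,\cc')$ at scale $K$, and it satisfies \eqref{tails} in place of $\Psi$.

\medskip
{\bf Step 2.} Suppose that $\cc$ or $\cc'$ is not a minimum. Lemma \ref{quad} with $t=|\ln h|/(12\Lambda)$ shows that the corresponding term of \eqref{split} is $\OO(h^\alpha)$. In the remaining terms, Lemma \ref{quad} i) gives
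\[
\<\Psi'_0,\Psi_{\cc\cc'}\>=\<\Psi'_{2n},\Psi^\flat\>+\OO(h^\alpha),\qquad\Psi^\flat=e^{-2inL^\flat}\Psi_{\cc\cc'} .
\]

\medskip
{\bf Step 3.} Suppose that $\cc\ne\cc'$ are minima. Let $u=\mathbf 1_{[-n-1,-n]}\frac{\cc-\cc'}{|\cc-\cc'|}$. We have $\nabla W(\cc)=-\cc$, $\nabla W(\cc')=-\cc'$ and $\int g=\int\bar g=2\sqrt{\gamma/\tau}$. So \eqref{pull}, \eqref{tails} and Lemma \ref{quad} i) give
\[
a(u)\Psi^\flat=i\sqrt{2\gamma/(\tau h)}\,|\cc-\cc'|\,\Psi^\flat+\OO(K).
\]
On the other hand $\|a^*(u)\Psi'_{2n}\|\le2$, by \eqref{tails}. Hence $\<\Psi'_{2n},\Psi^\flat\>=\OO(K\sqrt h)$.

\medskip
{\bf Step 4.} Suppose that $\cc=\cc'$ is a minimum. We may take $M=V''(\cc)$ diagonal. By Lemma \ref{lang} iii) and time reversal, the coefficients of the fields $q^\flat(t),\tilde q^\flat(t)$ are bounded uniformly in $t\in\R$. By \eqref{pull}, the limits
\[
b^\pm(r)=\lim_{t\to\mp\infty}a(r-t)^\flat(t)
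\]
therefore exist when tested against functions in $L^1\cap L^2$. Each family satisfies the canonical commutation relations, and $b^\pm(r)^\flat(t)=b^\pm(r+t)$. Formula \eqref{pull} also gives
\begin{equation}\label{bpm}
\|b^\pm(r)\Xi\|\le\|a(r)\Xi\|+Ch^{-1/2}\Big|\int_r^{\pm\infty}|g|\,\Big|\;\|(\NN+1)^{1/2}\Xi\|
\end{equation}
for any $\Xi$. Let $\varphi^+$ denote the fields built from $b^+$. Start the Langevin equation at a time which tends to $-\infty$. We find that $(\partial_t^2+\gamma\partial_t+M)(q^\flat-\cc)$ equals, on all of $\R$, the noise $\xi^+$ with $a$ replaced by $b^+$. This equation has only one bounded solution, so
\begin{equation}\label{qb}
q^\flat(t)-\cc=\sqrt h\,\varphi^+\big((\Delta_1/\Delta_M)(D)g_t\big).
\end{equation}
The same holds for $\tilde q^\flat$, with $\bar g$. Since $\int g=\int\bar g$, \eqref{pull} gives
\[
b^-(r)-b^+(r)=-\frac{i(M-1)}{\sqrt{2h}}\int_\R\Big(g(r-t)(q^\flat(t)-\cc)-\bar g(r-t)(\tilde q^\flat(t)-\cc)\Big)dt .
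\]
Insert \eqref{qb} and take the Fourier transform. The creation operators cancel, since both terms contain them with the factor $\hat g(\omega)\hat g(-\omega)$. The annihilation operators come with the factor $\hat g(\omega)^2-\hat g(-\omega)^2=2\gamma\omega/(\pi|\Delta_1|^2)$. We obtain
\[
\hat b^-=\Big(1-\frac{2i\gamma\omega(M-1)}{\Delta_1\overline{\Delta_M}}\Big)\hat b^+=\frac{\overline{\Delta_1}\Delta_M}{\Delta_1\overline{\Delta_M}}\,\hat b^+ .
\]
So $b^+-b^-$ is the convolution of $b^-$ with a bounded, exponentially decaying kernel. By \eqref{tails}, \eqref{bpm} and the covariance of $b^+$,
\begin{equation}\label{empty}
\int_{r<-n}\|b^+(r)\Psi'_{2n}\|^2dr+\int_{r>-n}\|b^+(r)\Psi^\flat\|^2dr=\OO(h^\infty).
\end{equation}

Let $E_\pm$ be the projector on the joint kernel of the $b^+(u)$ with $u$ supported in $\{\pm(r+n)>0\}$. Orthonormal modes have commuting number operators with integer spectrum. Hence $E_+$ and $E_-$ commute, and \eqref{empty} gives
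\[
\<\Psi'_{2n},\Psi^\flat\>=\<\Psi'_{2n},E_-E_+\Psi^\flat\>+\OO(h^\infty).
\]
We claim that $E_-E_+$ has rank at most one. By \eqref{qb}, \eqref{volt} and time reversal, all the $q_0(t),\tilde q_0(t)$ are, up to constants, fields $\varphi^+$. The vectors $g_t,\bar g_t$ span a dense real subspace of $L^2$, because $\hat g(\omega)^2\ne\hat g(-\omega)^2$ for $\omega\ne0$. So the operators $e^{i\varphi^+(u)}$ act irreducibly. For $\Xi,\Xi'$ in the range of $E_-E_+$, we have $\<\Xi',e^{i\varphi^+(u)}\Xi\>=e^{-\|u\|^2/4}\<\Xi',\Xi\>$. This range thus cannot contain two orthogonal unit vectors.

Up to $\OO(h^\alpha)$, each minimum contributes to \eqref{split} a sesquilinear form in $(\Upsilon',\Upsilon)$ of rank at most one, and nothing else contributes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\Pi_0$ be the orthogonal projector on the span of the $e_j$. By \eqref{quasi} and the bound $\|e_j\|_\kappa=\OO(h^{-1/2})$, both $Z(t)\Pi_0$ and $\Pi_0Z(t)$ equal $\Pi_0+\OO(\delta+e^{-\alpha/h})$ for $0\le t\le T$. Hence
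\[
Z(T)=\Pi_0+Z'+\OO(\delta+e^{-\alpha/h}),\qquad Z'=(1-\Pi_0)Z(T)(1-\Pi_0).
\]
Since $\|Z'\|\le1$, the singular value of order $n_0+1$ of $\Pi_0+Z'$ is $\|Z'\|$. Proposition \ref{rank} then gives $Z'=\OO(h^\alpha)$. The resolvent of $\Pi_0+Z'$ is $\OO(|z|^{-1}+|z-1|^{-1})$ for $|z|\ge2\|Z'\|$. For $\ell=h^{-2}$, the spectral statements follow by perturbation. The last statement follows from Lemma \ref{semi}.
\end{proof}

With $\ell=|\ln h|^2$, the same decomposition and Lemma \ref{semi} give $Z(t)=\Pi_0+\OO(h^\infty)$ for $|\ln h|^3\le t\le h^{-5}$. By Lemma \ref{val}, a wave packet $\Psi$ at a loop other than the $\m_j$ therefore satisfies
\begin{equation}\label{long}
\<\Psi,e^{-itL}\Psi\>=\OO(h^\infty)\qquad\text{for }|\ln h|^3\le t\le h^{-5}.
\end{equation}

\section{Flux analysis and proof of the main theorem}\label{s5}

We now assume Hypothesis \ref{h2} and take $\ell=h^{-2}$. Let $\rho$ be the cylindrical function of Lemma \ref{div}, whose zero set is our dividing surface. Near a pass $z$ it is affine: $\rho(x)=\beta(x-z)$, where $\beta(y)=\int\beta\cdot y$. Fix a smooth function $\vartheta$, equal to $0$ on $]-\infty,-1]$ and to $1$ on $[1,\infty[$. The quasimodes and the flux are
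\[
\theta=\vartheta(\rho/\sqrt h),\qquad\Theta_1=\II_V(1-\theta),\qquad\Theta_2=\II_V\theta,\qquad\psi=-L\Theta_2=\II_V\dot\theta .
\]
By Lemmas \ref{refl} and \ref{div}, $\m_2$ is the only minimum of $S$ on $\{\rho(x)\ge0,\ \rho(\check x)\ge0\}$. The same holds for $\m_1$ with the opposite signs. By Lemmas \ref{lap} and \ref{wp}, $\ZZ_j^{-1/2}\Theta_j$ is a wave packet at $\m_j$ and
\begin{equation}\label{Zj}
\|\Theta_j\|^2=\ZZ_j(1+o(1)),\qquad\ZZ_j=(\det Q_{\m_j})^{-1/2}e^{-S(\m_j)/h}.
\end{equation}
In the same way, the minima of $S$ on $\{\rho(x)=\rho(\check x)=0\}$ are the passes. At a pass $z$, the form $Q_z$ is positive definite on $\LL=\{\beta(y)=\beta(\check y)=0\}$. So Lemma \ref{lap} applies to
\[
\CC_h=\big\{|\rho(x)|+|\rho(\check x)|\le C\sqrt h(1+\|x\|)\big\},
\]
after cutting this set into two pieces in Case B. The number $\Phi=k_j\ZZ_j$ does not depend on $j$. In Cases A and B respectively, it equals
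\[
\frac{\lambda}{2\pi}\,\mathcal D\,e^{-S_*/h}\qquad\text{and}\qquad\frac{\|\dot x_*\|_{L^2}}{\sqrt{2\pi h}}\,\mathcal D'\,e^{-S_*/h},
\]
where $\mathcal D=|\det Q_\s|^{-1/2}$ and $\mathcal D'=|\det'Q_{x_*}|^{-1/2}$.

\begin{proposition}\label{flux}
Let $\FF(t)=\<\psi,e^{-itL}\psi\>$. Then $\|\psi\|^2=\OO(h^{-1}e^{-S_*/h})$ and, uniformly for $h^{-1}\le t\le h^{-5}$,
\[
\int_{-t}^t\FF(t')\,dt'=2\Phi(1+o(1)).
\]
\end{proposition}

\begin{proof}
We have $\FF(-t)=\overline{\FF(t)}$. By Lemma \ref{FK} and \eqref{OS}, for small real $\sigma$,
\begin{equation}\label{lapl}
\FF(-i\sigma)=\int\dot\theta(\check x)\,\dot\theta(x^\sigma)\,d\mathbb M_h,\qquad
\dot\theta=h^{-1/2}\vartheta'(\rho/\sqrt h)\,\dot\rho .
\end{equation}
This is the Laplace transform of a positive measure. If such transforms converge on a real neighborhood of $0$, they converge on the imaginary axis to the analytic continuation of the limit. In each case we first dominate $\FF$, and then compute the limit of \eqref{lapl}.

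\medskip
{\bf Case A, domination.} By Lemmas \ref{wp} and \ref{val}, $\psi_0=e^{S_*/2h}\psi$ is a wave packet at $\s$. It is outgoing, and localized at $(\s,\s)$ at scale $1$. For $t\ge0$, let $t_1=\min(t,|\ln h|/(12\Lambda))$. We apply Lemma \ref{quad} at time $t_1$, with $\Psi=\psi_0$ and the outgoing vector $\Psi'=e^{i(t-t_1)L}\psi_0$. It gives
\[
e^{S_*/h}|\FF(t)|\le C(e^{-\alpha t}+h^\alpha).
\]
For $|\ln h|^3\le t\le h^{-5}$, the left side is $\OO(h^\infty)$ by \eqref{long}. It is therefore enough to show that $e^{S_*/h}\FF$ has a pointwise limit whose integral is $\lambda\mathcal D/\pi$.

\medskip
{\bf Case A, limit.} Put $Y_1=\beta(y^\sigma)$ and $Y_2=\beta(\check y)$. Let $\dot Y_1,\dot Y_2$ be the values of $\beta$ on the derivatives of the loops $y^\sigma,\check y$. By Lemma \ref{lap} and the last sentence of Lemma \ref{div},
\[
e^{S_*/h}\FF(-i\sigma)\longrightarrow f_0(\sigma)=\int\vartheta'(Y_1)\vartheta'(Y_2)\dot Y_1\dot Y_2\,d\mathbb M^\s .
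\]
Let $\mathcal G$ be the convolution kernel of $Q_\s^{-1}$. The formal covariance of $Y=(Y_1,Y_2)$ is
\[
\Sigma=\begin{pmatrix}\Gamma_0&\Gamma\\\Gamma&\Gamma_0\end{pmatrix},\qquad
\Gamma_0=\<\beta,Q_\s^{-1}\beta\>,\qquad
\Gamma(\sigma)=\iint\beta(\sigma_1)\cdot\mathcal G(\sigma_1+\sigma_2+\sigma)\beta(\sigma_2)\,d\sigma_1d\sigma_2 .
\]
The form $Q_\s$ is non-degenerate, has index one and is positive definite on $\{Y=0\}$. Thus $\det\Sigma<0$. Gaussian integration over the fibers shows that $Y$ has under $\mathbb M^\s$ the density $\frac{\mathcal D}{2\pi}|\det\Sigma|^{-1/2}e^{-Y\cdot\Sigma^{-1}Y/2}$. Since $Y_1-Y_2$ vanishes on constant loops and $Q_\s>0$ on loops of mean zero, we have $\Gamma_0-\Gamma>0$. It follows that
\begin{equation}\label{neg}
\Gamma(0)<-|\Gamma_0| .
\end{equation}

We claim that $f_0=H'$, where
\begin{equation}\label{H}
H(\sigma)=\Gamma'(\sigma)\int\vartheta'(Y_1)\vartheta'(Y_2)\,d\mathbb M^\s
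=\frac{\mathcal D\,\Gamma'}{2\pi\sqrt{\Gamma^2-\Gamma_0^2}}\int_{\R^2}\vartheta'(Y_1)\vartheta'(Y_2)e^{-Y\cdot\Sigma^{-1}Y/2}dY .
\end{equation}
To see this, multiply $\mathbb M^\s$ by $e^{-w|\int y|^2}$. For large $w$ we get a finite Gaussian measure, invariant under shifts and reflection. The function $\Gamma'$ is unchanged, since only the constant mode is affected. For this measure, the derivative in $\sigma$ of $\int\vartheta(Y_1)\vartheta(Y_2)$ is the middle term of \eqref{H}, by Gaussian integration by parts. Its second derivative is the integral defining $f_0$, by shift invariance. So $H(\sigma)-H(0)=\int_0^\sigma f_0$ for large $w$. By the proof of Lemma \ref{lap}, the integrals on both sides converge absolutely for $\Re w\ge0$, uniformly in small $\sigma$. They are analytic in $\Re w>0$ and continuous at $w=0$, which proves the claim.

We now continue $H$ to imaginary $\sigma$. Formula \eqref{kk} remains true when $1$ is replaced by a positive eigenvalue of $V''(\s)$. For the eigenvalue $-\mu$, one must add $\frac{2\lambda}{2\lambda+\gamma}(\nu^2-\lambda^2)^{-1}$ to its right side. This term contributes to $\mathcal G$ a multiple of $\cos\lambda(\sigma-\tau/2)$ on $[0,\tau]$. Consequently
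\[
\Gamma(\sigma)=\int e^{-\sigma\omega}d\mathfrak m(\omega)-c_1\cos\lambda\sigma-c_2\sin\lambda\sigma ,
\]
where $c_1,c_2$ are real and $\mathfrak m$ is a positive measure. It has small exponential moments, because $\beta$ is supported inside $]0,\tau/2[$. By \eqref{neg}, $c_1>0$. So $\Re\Gamma(it)\le\Gamma(0)<-|\Gamma_0|$ for all real $t$. The right side of \eqref{H} thus continues along the imaginary axis, with the branch $\sqrt{\Gamma^2-\Gamma_0^2}\sim-\Gamma$ at infinity. As $t\to\pm\infty$, we have $\Sigma^{-1}\to0$ and $\Gamma'/\Gamma\to\mp i\lambda$ at $\sigma=it$. Hence $H(it)\to\pm i\lambda\mathcal D/2\pi$. We conclude that $e^{S_*/h}\FF(t)\to H'(it)$ and $\int_\R H'(it)dt=\lambda\mathcal D/\pi$.

\medskip
{\bf Case B, domination.} Split $\dot\theta$ with a cylindrical partition of unity which separates the two passes. By Lemma \ref{wp}, $\sqrt h\,e^{S_*/2h}\psi$ is a sum of two wave packets $\psi_z$, one at each pass $z$. Let $f$ be in the unit ball of $H_0^1(]0,1[)$. By Lemmas \ref{lang} i) and \ref{val}, the field $\xi^+(f)$ is concentrated at $\int fN_z(\cdot+t)$ in the vector $e^{-itL}\psi_z$, in the sense of \eqref{sep} and uniformly in $t\ge0$.

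If $z,z'$ are passes, then $N_z$ and $N_{z'}$ are nonzero Dirichlet series whose leading coefficients have the same norm. So $N_z(\cdot+t)\ne N_{z'}$ on $]0,1[$ for $0<t\le\infty$. At $t=0$, equality holds only if $z=z'$, and then the derivative in $t$ is not zero. The distance between these two functions in $H^{-1}(]0,1[)$ is therefore at least $\alpha\min(t,1)$. By \eqref{sep}, for every $m$,
\[
h\,e^{S_*/h}|\FF(t)|\le C_m\big(1+\min(|t|,1)/\sqrt h\big)^{-m}.
\]
It is now enough to show that $he^{S_*/h}\FF(\sqrt h\,t)$ has a pointwise limit whose integral is $2\mathcal D'\|\dot x_*\|_{L^2}/\sqrt{2\pi}$.

\medskip
{\bf Case B, limit.} Take $\sigma=\sqrt h\,w$ in \eqref{lapl}. Fix a pass $z$ and put $c=\beta(\dot z)$, which is not zero by Lemma \ref{div}. Let $Y_e,Y_o$ be the values of $\beta$ on the even and odd parts of $y$. By Lemma \ref{lap}, the contribution of $z$ to $he^{S_*/h}\FF(-i\sqrt h\,w)$ tends to
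\begin{equation}\label{limB}
c^2\int\vartheta'(Y_e+Y_o+cw)\,\vartheta'(Y_e-Y_o)\,d\mathbb M^z .
\end{equation}
The measure $\mathbb M^z$ is the product of its even and odd parts. On even loops, $Q_z$ has index one and is positive definite on $\ker\beta$, so $Y_e$ has a negative formal variance $-v$. On odd loops, $Q_z\ge0$ and its kernel is spanned by the unit vector $\dot z/\|\dot z\|_{L^2}$, on which $\beta$ equals $c/\|\dot z\|_{L^2}$. By Gaussian integration over the fibers, the density of $(Y_e,Y_o)$ is
\[
\mathcal D'\;\frac{e^{Y_e^2/2v}}{\sqrt{2\pi v}}\;\frac{\|\dot z\|_{L^2}}{\sqrt{2\pi}\,|c|}.
\]
Taking the two arguments of $\vartheta'$ as variables, we see that \eqref{limB} equals
\[
\frac{\mathcal D'\|\dot x_*\|_{L^2}}{\sqrt{2\pi}}\iint\vartheta'(s_1)\vartheta'(s_2)\,\frac{|c|}{\sqrt{8\pi v}}\,e^{(s_1+s_2-cw)^2/8v}\,ds_1ds_2 .
\]
This is an entire function of $w$. For $w=it$, the double integral has integral $1$ over $t\in\R$. Adding the contributions of the two passes, we obtain the result.
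\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\Pi_V$ be the orthogonal projector on $\Omega_V$. By \eqref{aI} and \eqref{OS}, $\|\Omega_V\|_\kappa\le Ch^{-1/2}\|\Omega_V\|$. Hence, uniformly in $t,t'\ge0$, the contractions $Z^\perp(t)=(1-\Pi_V)Z(t)(1-\Pi_V)$ satisfy
\begin{equation}\label{perp}
Z(t)=\Pi_V+Z^\perp(t)+\OO(\delta),\qquad Z^\perp(t+t')=Z^\perp(t)Z^\perp(t')+\OO(\delta).
\end{equation}
Since $Z(T)=\Pi_0+\OO(h^\alpha)$, the operator $Z^\perp(T)$ is within $\OO(h^\alpha)$ of an orthogonal projector of rank one. It has a simple eigenvalue near $1$, with a uniformly bounded spectral projector $\Pi$. This eigenvalue is real, because $Z^\perp(T)$ commutes with $J$. We write it $e^{-kT}$ with $k\ge0$. By \eqref{perp}, the two eigenvalues of Theorem \ref{t1} are $1+\OO(\delta)$ and $e^{-kT}+\OO(\delta)$. In particular $k=\OO(e^{-\alpha/h})$.

We have $Z^\perp(T)^m=e^{-kmT}\Pi+\OO(2^{-m})$. Telescoping the second formula of \eqref{perp}, we get, for $m\ge1$ and all $\Psi,\Psi'$,
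\begin{equation}\label{exp}
\big|\big\<\Psi',\big(e^{-imTL}-\Pi_V-e^{-kmT}\Pi\big)\Psi\big\>\big|
\le C\Big(2^{-m}+\delta\min\Big(m,\frac1{kT}\Big)\Big)\|\Psi\|_\kappa\|\Psi'\|_\kappa .
\end{equation}

Let $\Theta=(1-\Pi_V)\Theta_2$, so that $L\Theta=-\psi$ and $\|\Theta\|_\kappa\le e^{C/h}$. Since $\Omega_V=\Theta_1+\Theta_2$, formula \eqref{Zj} and Lemma \ref{val} give
\[
\|\Theta\|^2=\frac{\|\Theta_1\|^2\|\Theta_2\|^2-|\<\Theta_1,\Theta_2\>|^2}{\|\Theta_1+\Theta_2\|^2}=\frac{\ZZ_1\ZZ_2}{\ZZ_1+\ZZ_2}(1+o(1)).
\]
Put $f(t)=\Re\<\Theta,e^{-itL}\Theta\>$ and $T_1=\lceil h^{-2}\rceil T$. As $S_*>S(\m_j)$, the ratio $\|\psi\|/\|\Theta\|$ is exponentially small. Thus $f(T_1)=\|\Theta\|^2(1+o(1))$. By \eqref{exp},
\[
f(T_1)-f(2T_1)=(1-e^{-kT_1})f(T_1)+\OO(e^{-\alpha/h^2}).
\]
On the other hand, $-f'(t)=\frac12\int_{-t}^t\FF$. By Proposition \ref{flux}, the left side equals $\Phi T_1(1+o(1))$. Since $\Phi\ge e^{-C/h}$ and $kT_1\to0$, we conclude that
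\[
k=\Phi\big(\ZZ_1^{-1}+\ZZ_2^{-1}\big)(1+o(1))=(k_1+k_2)(1+o(1)).
\]
In particular $kT\gg\delta$. The two eigenvalues of $Z(T)$ then lie in disjoint discs of radius $\OO(\delta)$ centered on the real axis. They are real, because $Z(T)$ commutes with $J$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\bar\chi(t)=\<e_1,\chi(q(t))e_1\>$. Then $\bar\chi(0)=\chi(\m_1)+o(1)$. By \eqref{quasi}, $\bar\chi$ varies by $o(1)$ on any interval of length $T_1$.

Write $e^{-E^2+\tau E/2}=\int v(t)e^{itE}dt$, where $|v(t)|\le Ce^{-t^2/4}$. By \eqref{quasi} and Lemma \ref{FK},
\[
e_1=e^{-L'^2}e_1+o(1)=B\Omega_V+o(1),\qquad B=\frac1{\|\Omega_{V_1}\|}\int v(t)e^{itL'}e^{-itL}dt .
\]
By the Dyson expansion, $B$ belongs to the von Neumann algebra generated by the $\tilde q_0(t')$. It therefore commutes with every $\chi(q(t))$. So, uniformly in $t$,
\[
\bar\chi(t)=\<e^{-itL}B^*e_1,\chi(q)\Omega_V\>+o(1).
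\]
By uniform approximation on compact sets, and because $q(t)$ will be shown to concentrate at the two minima, it is enough to treat $\chi\in C_0^\infty$. Then $\|\chi(q)\Omega_V\|_\kappa\le e^{C/h}$. The last bound of Lemma \ref{semi} also holds for $L'$, and it gives $\|B^*e_1\|_\kappa\le e^{C/h}$. As $k\ge e^{-C/h}$, formula \eqref{exp} shows that
\[
\bar\chi(mT)=\bar\chi_\infty+\bar\chi_1e^{-kmT}+o(1)
\]
uniformly for $mT\ge T_1$, where $\bar\chi_1$ does not depend on $m$ and
\[
\bar\chi_\infty=\<e_1,B\Omega_V\>\frac{\<\Omega_V,\chi(q)\Omega_V\>}{\|\Omega_V\|^2}=\frac{\ZZ_1\chi(\m_1)+\ZZ_2\chi(\m_2)}{\ZZ_1+\ZZ_2}+o(1).
\]
Taking $mT=T_1$, we find $\bar\chi_1=\chi(\m_1)-\bar\chi_\infty+o(1)$. Finally $\ZZ_1/(\ZZ_1+\ZZ_2)=k_2/(k_1+k_2)$, and $e^{-kt}-e^{-(k_1+k_2)t}=o(1)$ uniformly in $t\ge0$. This proves the formula for $\chi\in C_0^\infty$. Choosing $\chi=1$ near $\m_1$ and $\m_2$ gives the concentration used above.
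\end{proof}

\appendix
\section{Reflection positivity, dividing surface and examples}

For a loop $x$, let $x_+$ and $x_-$ be the even loops which coincide with $x$ on $[0,\tau/2]$ and on $[-\tau/2,0]$ respectively. A cylindrical function satisfies $F(x)=F(x_+)$ and $F(\check x)=F(x_-)$.

\begin{lemma}\label{refl}
We have $S(x)\ge\frac12(S(x_+)+S(x_-))$, with equality only if $x$ is even. The same holds for the quadratic form $Q_z$ when $z$ is even.
\end{lemma}

\begin{proof}
The local terms give an equality. The form of $|\partial_\sigma|$ is $\frac1{2\pi}\iint|x(\sigma)-x(\sigma')|^2\mathcal K(\sigma-\sigma')$, where, for $0<\sigma<\tau$,
\[
\mathcal K(\sigma)=\sum_{n\in\mathbb Z}\frac1{(\sigma+n\tau)^2}=\int_\R\frac{\omega e^{-\sigma\omega}}{1-e^{-\tau\omega}}\,d\omega .
\]
If $x_o$ is the odd part of $x$, we obtain
\[
S(x)-\frac{S(x_+)+S(x_-)}2=\frac{2\gamma}\pi\int_\R\frac{\omega}{1-e^{-\tau\omega}}\Big|\int_0^{\tau/2}e^{-\sigma\omega}x_o(\sigma)\,d\sigma\Big|^2d\omega ,
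\]
which is positive unless $x_o=0$. The proof for $Q_z$ is the same.
\end{proof}

\begin{lemma}\label{div}
Under Hypothesis \ref{h2}, $Q_{x_*}$ has index one on $\EE$, and the assertions made in Cases A and B of the introduction hold. In Case B the two passes are distinct. There is a cylindrical function $\rho$, with bounded derivatives, such that:
\begin{enumerate}[i)]
\item on $\EE\cap\{S\le S_*\}$, $\rho$ vanishes only at the passes;
\item near each pass $z$ we have $\rho(x)=\beta(x-z)$, for a linear form $\beta=\beta_z$ such that $Q_z$ is positive definite on $\EE\cap\ker\beta$, and $\beta(\dot z)\ne0$ in Case B;
\item $\rho(\m_1)<0<\rho(\m_2)$, and $\m_1$, $\m_2$ are the only minima of $S$ on $\EE\cap\{\rho\le0\}$ and $\EE\cap\{\rho\ge0\}$ respectively.
\end{enumerate}
In Case A, the function $x\mapsto\rho(x^\sigma)$ has the same properties for small $\sigma$.
\end{lemma}

\begin{proof}
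Let $z$ be a non-constant even critical loop. Then $\dot z$ is odd and $Q_z\dot z=0$. By Lemma \ref{refl},
\begin{equation}\label{zdot}
\<(\dot z)_+,Q_z(\dot z)_+\><0 .
\end{equation}
So the only local minima of $S|_\EE$ are $\m_1$ and $\m_2$.

We use the classical reduction to finite dimension. For $N$ large, $S$ is uniformly convex in the Fourier modes $|n|>N$. Minimizing over them gives a smooth function $S_N$ of the first $N+1$ cosine coefficients, which tends to infinity at infinity. It has the same critical points, indices, nullities and mountain pass level as $S|_\EE$. Each component of $\{S_N<S_*\}$ contains a local minimum. There are thus two components, $O_1\ni\m_1$ and $O_2\ni\m_2$. Their closures cover $\{S_N\le S_*\}$, and they meet by the definition of $S_*$. They can only meet at a critical point, which must have index one. The shift by $\tau/2$ preserves $O_1$ and $O_2$. So $\overline{O_1}\cap\overline{O_2}$ is exactly the set of passes.

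Near each pass, take an affine function which vanishes along the positive spectral subspace of the Hessian and is negative on $O_1$. Glue these functions with the constants $\mp1$ by a partition of unity. We get a function which is negative on $\overline{O_1}$ and positive on $\overline{O_2}$, except at the passes. As a function of the cosine coefficients of $x$, it satisfies i), iii) and the first part of ii). Now replace the cosines on $[0,\tau/2]$ by functions in $C_0^\infty(]0,\tau/2[)$ which are close to them in $L^1$ and have the same integrals against the components of the passes. The properties persist. Near the passes, this is because $Q_z$ stays uniformly coercive on $\EE\cap\ker\beta$. Elsewhere, it is because $\{S\le S_*\}$ is compact for the uniform norm. In Case A, a small shift of the test functions is a perturbation of the same kind.

In Case A, $Q_\s$ acts on the mode $n$ as $\nu_n^2+\gamma|\nu_n|+V''(\s)$. Since it is non-degenerate of index one on $\EE$, the matrix $V''(\s)$ has exactly one negative eigenvalue $-\mu$, and $\nu_1^2+\gamma\nu_1>\mu$. This means that $\lambda\tau<2\pi$.

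In Case B, \eqref{zdot} shows that $\beta(\dot z)\ne0$. By Lemma \ref{refl}, $Q_z$ is positive definite on the odd loops in $\ker\beta$. It is thus non-negative on odd loops, and $\ker Q_z=\R\dot z$. Suppose that $z$ had period $\tau/2$. Then \eqref{zdot}, applied on $\R/\frac\tau2\mathbb Z$, would give a negative even direction of period $\tau/2$. It would be $Q_z$-orthogonal to $(\dot z)_+$, which changes sign under the shift by $\tau/2$. The index on $\EE$ would be at least two. So the passes are distinct.
\end{proof}

We finish with the examples mentioned in the introduction. Let $n_0=2$ and assume that $\nu_1^2+\gamma\nu_1+V''>0$ on $\R^d$, which is true for small $\tau$. Then $S$ is strictly convex on the loops with a given mean $\bar x$, and its only critical point among them is the constant $\bar x$. So all critical loops are constant and non-degenerate, and $S(x)\ge\tau V(\bar x)$. It follows that $S_*/\tau$ is the mountain pass level of $V$. Hypothesis \ref{h2} holds as soon as $V$ has only one critical point at that level.

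Now let $d=1$, and let $V$ be even with three critical points, $V''(x)>V''(0)=-\mu$ for $x\ne0$, and $V^{(4)}(0)>0$. The preceding argument covers all $\tau<2\pi/\lambda$. It also shows that the critical loops are constant for $\tau=2\pi/\lambda$. By compactness, for slightly larger $\tau$ the non-constant critical loops are close to $0$. The supercritical pitchfork bifurcation in the mode $\cos\nu_1\sigma$ produces exactly two even ones. They are non-degenerate, are exchanged by the shift, and have action less than $\tau V(0)$. The loop $0$ now has index two in $\EE$, so its level is not $S_*$. Hypothesis \ref{h2} therefore holds, in Case B.

\end{document}
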